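\documentclass[english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\TT}{\mathcal T}
\newcommand{\norm}[1]{\left\|#1\right\|}

\begin{document}

\title[Product formulas with logarithmic precision]{Unitary developments of axis paths and the precision of product formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how many exponentials of $A_1,\dots,A_d$ must be multiplied to approximate $\exp(T(A_1+\dots+A_d))$ within $\varepsilon$, with coefficients that do not depend on the anti-Hermitian operators $A_j$. We construct product formulas whose length is linear in $T$ up to factors polylogarithmic in $T/\varepsilon$. We furthermore prove a lower bound which shows that, under the normalization $\sum\norm{A_j}\le1$, the optimal length is $dT(\log 1/\varepsilon)^{1+o(1)}$ whenever $\log(1/\varepsilon)\le T\le\varepsilon^{-1/4}$. We apply the construction to lattice Hamiltonians.
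\end{abstract}

\maketitle

\section{Introduction}

An evolution is often generated by a sum of terms, each of which is easy to exponentiate on its own. One then tries to reproduce the evolution by letting the terms act one at a time. This leads to a \emph{product formula}
\begin{equation}\label{eq_formula}
e^{a_1A_{j(1)}}e^{a_2A_{j(2)}}\cdots e^{a_NA_{j(N)}}\approx e^{T(A_1+\dots+A_d)},
\end{equation}
in which the real numbers $a_i$ and the indices $j(i)$ are chosen without knowledge of the operators. Such formulas are the splitting methods of numerical analysis~\cite{BCM,HLW}, and they gave the first algorithm for quantum simulation~\cite{Lloyd}. Their cost is the number $N$ of exponentials.

Let $N_d(T,\varepsilon)$ be the least $N$ for which some formula~\eqref{eq_formula} has error at most $\varepsilon$ for all anti-Hermitian $A_j$ with $\sum\norm{A_j}\le1$. The formulas of Trotter~\cite{Trotter} and Strang~\cite{Strang} give bounds polynomial in $1/\varepsilon$. Yoshida~\cite{Yoshida} and Suzuki~\cite{Suzuki} found formulas of every order, with length exponential in the order. By optimizing the order, Berry, Ahokas, Cleve and Sanders~\cite{BACS} obtained, for fixed $d$,
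\begin{equation}\label{eq_old}
N_d(T,\varepsilon)\le T\exp\big(O(\sqrt{\log(T/\varepsilon)})\big).
\end{equation}
The dependence on the operators has since been refined considerably~\cite{CSTWZ}, but to our knowledge~\eqref{eq_old} is the best dependence on $\varepsilon$ established for product formulas.

A cost polylogarithmic in $1/\varepsilon$ has been reached by leaving the class~\eqref{eq_formula}. One may use auxiliary registers~\cite{BCCKS,LC}, take linear combinations of product formulas~\cite{LKW}, or extrapolate measured expectation values in the step size~\cite{RWW,WW}. This leaves the question of whether a single product of exponentials can achieve such a cost.

The purpose of this paper is to show that it can, and to determine the cost in a wide range of parameters. Our main result is that, for small $\varepsilon$, $L=\log(1/\varepsilon)$, $d\ge2$ and $1\le T\le\varepsilon^{-1/4}$,
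\begin{equation}\label{eq_main}
c\,\frac{dTL}{\log L}\le N_d(T,\varepsilon)\le C\,d(T+L)L\log^6L,
\end{equation}
where $c,C>0$ are absolute constants. In particular $N_d(T,\varepsilon)=dTL^{1+o(1)}$ if also $T\ge L$. The lower bound shows that the additive cost $O(T+L)$ of quantum signal processing~\cite{LC} is out of reach for product formulas. For $T$ much smaller than $L$ the two bounds do not match.

We use the language of signatures and developments, as in Chevyrev and Lyons~\cite{CL}. They place the signature of a path in a universal algebra, and treat its unitary developments as a Fourier transform, which separates points and is analytic under dilation. The two sides of~\eqref{eq_formula} are the developments of an axis-parallel path and of a straight line. For the upper bound we first approximate the exponential in an arbitrary Banach algebra, which gives control of complex dilations, and then use unitarity on the real axis to pass to long times. For the lower bound we extract from the two-dimensional developments the characteristic function of the corners of the path, and separate these corners quantitatively from the line.

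Two further ideas have known origins. We extrapolate in the step size by an alternating product, whose nodes and symmetry come from Uhrig's decoupling sequence~\cite{Uhrig} and its universality, proved by Yang and Liu~\cite{YL}. This requires irrational ratios of step sizes, which uniform meshes of a fixed interval cannot supply. We therefore use the double exponential meshes of Takahasi and Mori~\cite{TM}, for which the mesh parameter is a continuous variable.

The paper is organized as follows. Section~\ref{sec_axis} fixes notation for axis paths and their developments. Section~\ref{sec_alt} proves the extrapolation identity (Proposition~\ref{prop_alt}). In Section~\ref{sec_schemes} we show that a symmetric scheme on a double exponential mesh is exponentially close to an analytic function of the mesh parameter, and deduce a general composition result (Theorem~\ref{thm_comp}).

In Section~\ref{sec_formulas} we apply this result twice, first for unit time in an arbitrary Banach algebra (Theorem~\ref{thm_unit}), and then for long times in the unitary case. The outcome is Theorem~\ref{thm_upper}, the upper bound in~\eqref{eq_main}. Corollary~\ref{cor_lattice} treats lattice Hamiltonians.

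In Section~\ref{sec_lower} we prove the lower bound in~\eqref{eq_main} (Theorem~\ref{thm_lower}).

\section{Axis paths and their developments}\label{sec_axis}

All Banach algebras are complex and unital, with $\norm1=1$. The letters $c,C$ denote positive absolute constants which may change from line to line. Products are ordered with the index increasing from left to right.

Let $e_1,\dots,e_d$ be the standard basis of $\R^d$ and put $v=e_1+\dots+e_d$. An \emph{axis path} $\gamma$ with $N$ segments is a concatenation of straight segments $a_1e_{j(1)},\dots,a_Ne_{j(N)}$ with $a_i\in\R$. Its signature is
\[
S(\gamma)=\exp(a_1e_{j(1)})\cdots\exp(a_Ne_{j(N)}).
\]
This is an element of the algebra $E(\R^d)$ of tensor series with infinite radius of convergence. Every linear map $M$ from $\R^d$ to a Banach algebra $\B$ extends to a continuous homomorphism on $E(\R^d)$ (\cite{CL} Section~2). With $A_j=Me_j$, the \emph{development} $M(S(\gamma))$ is the left side of~\eqref{eq_formula}, and $M(\exp(Tv))=e^{TMv}$ is the right side.

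We write
\[
|M|=\sum_{j=1}^d\norm{Me_j},\qquad \Lambda(\gamma)=\max_{1\le j\le d}\ \sum_{i:\,j(i)=j}|a_i|.
\]
The function $\lambda\mapsto(\lambda M)(S(\gamma))$ is entire, and
\begin{equation}\label{eq_type}
\norm{(\lambda M)(S(\gamma))}\le\exp\big(|\lambda|\,\Lambda(\gamma)\,|M|\big),\qquad\lambda\in\C.
\end{equation}
We call $M$ \emph{unitary} if the $Me_j$ are bounded anti-Hermitian operators on a Hilbert space. In that case every development is a unitary operator.

\begin{definition}\label{def_N}
Let $N_d(T,\varepsilon)$ be the least number of segments of an axis path $\gamma$ in $\R^d$ such that $\norm{M(S(\gamma))-e^{TMv}}\le\varepsilon$ for every unitary $M$ with $|M|\le1$.
\end{definition}

An axis path is \emph{symmetric} if its list of segments is a palindrome. For such a path, $(-\lambda M)(S(\gamma))$ is the inverse of $(\lambda M)(S(\gamma))$.

\begin{example}\label{ex_Strang}
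The \emph{Strang path} has the $2d-1$ segments
\[
\tfrac12e_1,\ \dots,\ \tfrac12e_{d-1},\ e_d,\ \tfrac12e_{d-1},\ \dots,\ \tfrac12e_1.
\]
It is symmetric, has increment $v$, and has $\Lambda=1$.
\end{example}

\begin{remark}\label{rem_concat}
Let $\gamma$ be symmetric and let $h_1,\dots,h_R$ be a palindromic real sequence. The concatenation $\gamma'$ of the dilated paths $h_1\gamma,\dots,h_R\gamma$ is again symmetric. Its increment is $\sum h_i$ times that of $\gamma$, and $\Lambda(\gamma')=\Lambda(\gamma)\sum|h_i|$.
\end{remark}

\section{Alternating products}\label{sec_alt}

Richardson extrapolation recovers the value of a function at zero from a linear combination of its other values. The following result does the same using only products and inverses.

\begin{proposition}\label{prop_alt}
Let $g$ be an even holomorphic function from a disc around $0\in\C$ to a Banach algebra, with $g(0)=1$. Then for every $n\ge1$,
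\[
\prod_{j=1}^{2n-1}g\Big(z\sin\frac{\pi j}{2n}\Big)^{(-1)^{j+1}}=1+O(z^{2n})\qquad\text{as }z\to0.
\]
\end{proposition}

\begin{proof}
For $\theta\in\R$ and small $z$ define
\[
\Phi(z,\theta)=\prod_{j=0}^{2n-1}g\Big(z\sin\Big(\theta+\frac{\pi j}{2n}\Big)\Big)^{(-1)^{j+1}}=1+\sum_{m\ge1}z^{2m}\Phi_m(\theta).
\]
The product in the statement is $\Phi(z,0)$. Since $g$ and $g^{-1}$ are even, $\Phi_m$ is a linear combination of the functions $e^{2il\theta}$, $|l|\le m$, with coefficients in the algebra.

Let $1\le m<n$ and suppose that $\Phi_1,\dots,\Phi_{m-1}$ vanish identically. The function $\theta\mapsto g(z\sin\theta)$ has period $\pi$. Hence $\Phi(z,\theta+\pi/n)$ is obtained from $\Phi(z,\theta)$ by moving the first two factors to the end. This is a conjugation by an element $1+O(z^2)$, so it does not change the coefficient of $z^{2m}$. Thus $\Phi_m$ has period $\pi/n$, and since $m<n$ it is constant.

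At $\theta=\pi/(4n)$ the factors with indices $j$ and $2n-1-j$ are inverse to each other, because their angles add up to $\pi$. The product cancels from the middle outwards, and $\Phi(z,\pi/(4n))=1$. The constant $\Phi_m$ is therefore zero, and the claim follows by induction on $m$.
\end{proof}

\begin{cor}\label{cor_alt}
Suppose in addition that $g$ is holomorphic with $\norm{g-1}\le1/4$ on $\{|z|<\rho\}$. Then
\[
\norm{\prod_{j=1}^{2n-1}g\Big(\frac\rho4\sin\frac{\pi j}{2n}\Big)^{(-1)^{j+1}}-1}\le2\cdot9^{-n}.
\]
\end{cor}

\begin{proof}
We have $\norm{g^{\pm1}}\le4/3$, so $\norm{\Phi(z,0)-1}\le2(4/3)^{2n}$ for $|z|<\rho$. By Proposition~\ref{prop_alt} and the Schwarz lemma, this bound improves by the factor $4^{-2n}$ at $z=\rho/4$.
\end{proof}

\section{Symmetric schemes}\label{sec_schemes}

In this section we show how to turn a crude approximation of an exponential into a very accurate one by composition.

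\begin{definition}\label{def_scheme}
Let $t,\Lambda\ge1$. A \emph{$(t,\Lambda)$-scheme} in a Banach algebra $\B$ consists of an element $A\in\B$ and an entire function $\Psi:\C\to\B$ such that
\begin{enumerate}[label=\upshape(S\arabic*)]
\item\label{S1} $\norm A\le1$, and $\norm{e^{sA}}\le e$ for all $s\in[-t,t]$,
\item\label{S2} $\Psi(h)\Psi(-h)=1$ and $\norm{\Psi(h)}\le e^{\Lambda|h|}$ for all $h\in\C$, and
\item\label{S3} $\norm{\Psi(h)-e^{hA}}\le2|h|^2/t$ for all $h\in\C$ with $|h|\le1$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm_comp}
Let $t,\Lambda\ge1$ and let $n\ge3$ be an integer. There is a palindromic real sequence $h_1,\dots,h_R$, depending only on $t,\Lambda$ and $n$, with
\[
R\le Cn(n+\Lambda t)\log^2(n+\Lambda t),\qquad\sum_ih_i=t,\qquad\sum_i|h_i|=(2n-1)t,
\]
such that every $(t,\Lambda)$-scheme satisfies
\[
\norm{\Psi(h_1)\cdots\Psi(h_R)-e^{tA}}\le e^{-n}.
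\]
\end{theorem}

For the rest of the section we fix $t,\Lambda,n$ and a scheme $(A,\Psi)$, and we put
\[
\Omega=C_0(n+\Lambda t).
\]
Here $C_0$ is a sufficiently large absolute constant. The constants $C$ in Lemmas~\ref{lem_defect} and~\ref{lem_kernels} and in the proof of Proposition~\ref{prop_analytic} do not depend on it.

\subsection{Double exponential meshes}

Define
\[
\sigma(\tau)=\frac t2\tanh(\sinh\tau),\qquad\Delta_x(\tau)=\sigma(\tau+x/2)-\sigma(\tau-x/2).
\]
For $0<x<1/\Omega$ let $J=\lceil\log(4\Omega)/x\rceil$ and $r=t/2-\sigma((J+\frac12)x)$, and set
\begin{equation}\label{eq_pass}
P(x)=\Psi(r)\Big(\prod_{j=-J}^J\Psi(\Delta_x(jx))\Big)\Psi(r).
\end{equation}
The $2J+3$ steps in~\eqref{eq_pass} are positive, form a palindrome, and add up to $t$.

\begin{proposition}\label{prop_analytic}
There is an even holomorphic function $g:\{|x|<1/\Omega\}\to\B$, with $g(0)=1$ and $\norm{g-1}\le1/4$, such that
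\[
\norm{e^{-tA/2}P(x)e^{-tA/2}-g(x)}\le e^{-\Omega/4}\qquad\text{for all }0<x<1/\Omega.
\]
\end{proposition}

Exponentially small remainders of this kind are familiar from averaging and backward error analysis (\cite{Neishtadt}, \cite{HLW} Chapter~IX). We need analyticity in the mesh parameter, and give a direct proof in Section~\ref{subsec_analytic}. We first show how the theorem follows.

\begin{proof}[Proof of Theorem~\ref{thm_comp}]
Put $x_j=\frac1{4\Omega}\sin\frac{\pi j}{2n}$ and consider
\begin{equation}\label{eq_W}
W=P(x_1)P(x_2)^{-1}P(x_3)\cdots P(x_{2n-1}).
\end{equation}
By~\ref{S2}, $P(x)^{-1}$ is obtained from~\eqref{eq_pass} by changing the sign of every step. Hence $W=\Psi(h_1)\cdots\Psi(h_R)$ for a real sequence with $\sum h_i=t$ and $\sum|h_i|=(2n-1)t$. It is palindromic because $x_j=x_{2n-j}$. Its length satisfies
\[
R\le C\log(4\Omega)\sum_{j=1}^{2n-1}\frac1{x_j}\le C\,\Omega\log(4\Omega)\,n\log n,
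\]
which is the stated bound.

Let $Q_j=e^{-tA/2}P(x_j)e^{-tA/2}$. The exponentials between consecutive factors cancel, so
\[
W=e^{tA/2}\,Q_1Q_2^{-1}Q_3\cdots Q_{2n-1}\,e^{tA/2}.
\]
By Proposition~\ref{prop_analytic}, the elements $Q_j^{\pm1}$ and $g(x_j)^{\pm1}$ have norm at most $2$, and $\norm{Q_j^{\pm1}-g(x_j)^{\pm1}}\le4e^{-\Omega/4}$. Replacing every $Q_j$ by $g(x_j)$ therefore changes the alternating product by at most $8n4^ne^{-\Omega/4}\le9^{-n}$. By Corollary~\ref{cor_alt} and~\ref{S1},
\[
\norm{W-e^{tA}}\le3e^29^{-n}\le e^{-n},
\]
where we used $n\ge3$.
\end{proof}

\subsection{Analyticity in the mesh parameter}\label{subsec_analytic}

The idea of the proof of Proposition~\ref{prop_analytic} is that the partial products solve a difference equation with step $x$. Since the solution is analytic in a strip, it has almost no frequencies above $\Omega$. On the remaining frequencies the difference equation is an integral equation which makes sense for complex $x$.

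We first note that $\sigma$ is holomorphic near the strip $|\operatorname{Im}\tau|\le1/2$, and that on this strip
\begin{equation}\label{eq_sigma}
|\sigma'(\tau)|\le Ct\,e^{-|\operatorname{Re}\tau|},\qquad|\sigma(\tau)|\le Ct.
\end{equation}
Indeed, write $\sinh\tau=X+iY$ and $a=\operatorname{Re}\tau$. Then $|X|\ge0.87|\sinh a|$ and $|Y|\le0.48+0.56|X|$, so $\cos Y\ge1/2$ whenever $|X|\le1$. It follows that $|\cosh(X+iY)|^2=\sinh^2X+\cos^2Y\ge ce^{2|X|}$. Since $\sigma'(\tau)=\frac t2\cosh\tau/\cosh^2(\sinh\tau)$, we obtain~\eqref{eq_sigma}.

Put $U(\tau)=e^{\sigma(\tau)A}$ and define the error of a single step by
\[
E_x(\tau)=U(\tau-x/2)\,\Psi(\Delta_x(\tau))\,U(\tau+x/2)^{-1}.
\]

\begin{lem}\label{lem_defect}
For $\tau\in\R$ and complex $|x|<1/\Omega$ we have $\norm{E_x(\tau)-1}\le Ct|x|^2e^{-|\tau|}$. The formula
\[
b_x=\frac2x(E_x+1)^{-1}(E_x-1),\qquad b_0=0,
\]
defines an even holomorphic map $x\mapsto b_x\in L^1(\R,\B)$, and $\norm{b_x}_{L^1}\le C/C_0$.
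\end{lem}

\begin{proof}
By~\eqref{eq_sigma}, the quantities $|\Delta_x(\tau)|$ and $|\sigma(\tau\pm x/2)-\sigma(\tau)|$ are at most $Ct|x|e^{-|\tau|}\le1$. Since $\sigma(\tau)\in[-t/2,t/2]$, \ref{S1} shows that $U(\tau\pm x/2)$ and their inverses have norm at most $e^2$. The first claim follows from~\ref{S3} and the identity
\[
E_x(\tau)-1=U(\tau-x/2)\big(\Psi(\Delta_x(\tau))-e^{\Delta_x(\tau)A}\big)U(\tau+x/2)^{-1}.
\]
In particular $\norm{E_x-1}\le1$, so $E_x+1$ is invertible and $\norm{b_x(\tau)}\le Ct|x|e^{-|\tau|}$. This gives the $L^1$ bound. Together with holomorphy for each fixed $\tau$, it also gives holomorphy in $L^1$. Finally $E_{-x}=E_x^{-1}$ by~\ref{S2}, so $(E_x+1)^{-1}(E_x-1)$ is odd in $x$.
\end{proof}

We write $\widehat f(\omega)=\int f(\tau)e^{-i\omega\tau}d\tau$. Fix a smooth even function $\chi$ which equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. For $|x|<1/\Omega$ define Schwartz functions $k_x$ by
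\[
\widehat k_x(\omega)=\chi(\omega/\Omega)\,\frac{\omega x}2\cot\frac{\omega x}2,\qquad\widehat k_0(\omega)=\chi(\omega/\Omega).
\]

\begin{lem}\label{lem_kernels}
The map $x\mapsto k_x\in L^1(\R)$ is even and holomorphic, and $\norm{k_x}_{L^1}\le C$. If a $\B$-valued function $Y$ is continuous and bounded by $B$ on the strip $|\operatorname{Im}\tau|\le1/2$, and holomorphic in its interior, then
\[
\sup_{\tau\in\R}\norm{Y(\tau)-(k_0*Y)(\tau)}\le CBe^{-\Omega/2}.
\]
\end{lem}

\begin{proof}
Rescaling the frequency does not change the $L^1$ norm of a kernel. The first claim therefore follows because $y\mapsto\chi(\omega)\frac{\omega y}2\cot\frac{\omega y}2$ is an even holomorphic map from $\{|y|<2\}$ to the Schwartz space.

For the second claim, put $Y^*=Y(\cdot+i/2)+Y(\cdot-i/2)$. The Poisson formula for the strip gives $Y=p*Y^*$ on $\R$, where $\widehat p(\omega)=1/(2\cosh(\omega/2))$. Hence $Y-k_0*Y=q*Y^*$ with $\widehat q(\omega)=(1-\chi(\omega/\Omega))\widehat p(\omega)$, and
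\[
\norm q_{L^1}\le C\big(\norm{\widehat q}_{L^2}+\norm{\widehat q\,'}_{L^2}\big)\le Ce^{-\Omega/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_analytic}]
We begin by defining $g$. On the space of bounded continuous functions $f:\R\to\B$, with the uniform norm, consider the operator
\[
(\TT_xf)(\tau)=\int_{-\infty}^\tau\big(k_x*(fb_x)\big)(s)\,ds,\qquad|x|<1/\Omega.
\]
By Lemmas~\ref{lem_defect} and~\ref{lem_kernels}, $\TT_x$ is even and holomorphic in $x$, $\TT_0=0$, and $\norm{\TT_x}\le C/C_0\le1/5$. Every function $\TT_xf$ has a limit at $+\infty$. We may thus set
\[
\widetilde Y_x=(1-\TT_x)^{-1}1,\qquad g(x)=\lim_{\tau\to+\infty}\widetilde Y_x(\tau).
\]
Then $g$ is even and holomorphic, $g(0)=1$, and $\norm{g-1}\le1/4$.

Now fix a real $x\in(0,1/\Omega)$. For $|\operatorname{Im}\tau|\le1/2$ define
\[
G(\tau)=e^{-tA/2}\Big(\prod_{j\le0}\Psi\big(\Delta_x(\tau+(j-\tfrac12)x)\big)\Big)U(\tau)^{-1}.
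\]
By~\eqref{eq_sigma} the moduli of the steps have sum at most $Ct$, and the product converges locally uniformly. So $G$ is continuous on the strip and holomorphic inside it, and $\norm G\le e^{C\Lambda t}$ by~\ref{S1} and~\ref{S2}. On the real line $G(\tau)\to1$ as $\tau\to-\infty$, and
\[
G(\tau+x/2)=G(\tau-x/2)E_x(\tau).
\]
Put $Y(\tau)=\frac12\big(G(\tau+x/2)+G(\tau-x/2)\big)$ and $F=Yb_x$. Then $Y(\tau)=\frac12G(\tau-x/2)(E_x(\tau)+1)$, so that $G(\tau+x/2)-G(\tau-x/2)=xF(\tau)$. Averaging this identity over the points $\tau\pm x/2$ gives
\[
Y(\tau+x/2)-Y(\tau-x/2)=\frac x2\big(F(\tau+x/2)+F(\tau-x/2)\big).
\]
Convolve both sides with the Schwartz function whose Fourier transform is $\chi(\omega/\Omega)\,\omega/(2\sin(\omega x/2))$. The result is
\[
(k_0*Y)'=k_x*F.
\]
Since $Y$ is bounded and tends to $1$ at $-\infty$, integration gives $k_0*Y=1+\TT_xY$. Consequently $(1-\TT_x)(Y-\widetilde Y_x)=Y-k_0*Y$, and Lemma~\ref{lem_kernels} yields
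\[
\sup_{\tau\in\R}\norm{Y(\tau)-\widetilde Y_x(\tau)}\le Ce^{C\Lambda t-\Omega/2}.
\]
By telescoping, $G(jx+x/2)=\prod_{i\le j}E_x(ix)$. Taking $\tau=jx$ and letting $j\to\infty$, we conclude that
\begin{equation}\label{eq_infinite}
\Big\|\prod_{j\in\Z}E_x(jx)-g(x)\Big\|\le Ce^{C\Lambda t-\Omega/2}.
\end{equation}

It remains to truncate the product. Since $\sinh(Jx)\ge\Omega$, we have $r\le te^{-2\Omega}\le e^{-\Omega}$. Moreover
\[
e^{-tA/2}P(x)e^{-tA/2}=E_-\Big(\prod_{|j|\le J}E_x(jx)\Big)E_+,
\]
where $E_-=e^{-tA/2}\Psi(r)e^{(t/2-r)A}$ and $E_+=e^{(t/2-r)A}\Psi(r)e^{-tA/2}$. By~\ref{S1} and~\ref{S3}, the quantities $\norm{E_\pm-1}$ and $\sum_{|j|>J}\norm{E_x(jx)-1}$ are at most $Cr$. By Lemma~\ref{lem_defect}, all partial products of the $E_x(jx)$ are bounded by $C$. Hence $e^{-tA/2}P(x)e^{-tA/2}$ lies within $Ce^{-\Omega}$ of the infinite product in~\eqref{eq_infinite}. For $C_0$ large the two errors add up to at most $e^{-\Omega/4}$.
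\end{proof}

\section{Product formulas}\label{sec_formulas}

\subsection{Unit time}

Our first application of Theorem~\ref{thm_comp} requires no unitarity.

\begin{theorem}\label{thm_unit}
For all $d\ge1$ and $n\ge3$ there is a symmetric axis path $\gamma_n$ in $\R^d$, with increment $v$, with $\Lambda(\gamma_n)=2n-1$, and with at most $Cdn^2\log^2n$ segments, such that
\[
\norm{M(S(\gamma_n))-e^{Mv}}\le e^{-n}
\]
for every Banach algebra $\B$ and every linear map $M:\R^d\to\B$ with $|M|\le1$.
\end{theorem}

\begin{proof}
Let $\gamma$ be the Strang path, and put $A=Mv$ and $\Psi(h)=(hM)(S(\gamma))$. Properties~\ref{S1} and~\ref{S2} hold with $t=\Lambda=1$. The Taylor series of $\Psi(h)$ and $e^{hA}$ agree to first order and are both majorized by that of $e^{|h|}$. For $|h|\le1$ their difference thus has norm at most $2(e^{|h|}-1-|h|)\le2|h|^2$, which is~\ref{S3}. The claim follows from Theorem~\ref{thm_comp} and Remark~\ref{rem_concat}.
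\end{proof}

\begin{remark}
Theorem~\ref{thm_unit} is a statement about the signature alone. Taking for $\B$ the completion of the tensor algebra under a weighted $\ell^1$ norm, it gives
\[
\sum_{k\ge0}d^{-k}\norm{S(\gamma_n)^k-v^{\otimes k}/k!}_{\ell^1}\le e^{-n},
\]
where $S(\gamma_n)^k$ is the $k$-th level of the signature. We do not claim that $\gamma_n$ has high order in the classical sense. It satisfies the order conditions approximately, and the theorem bounds all of their defects together.
\end{remark}

\subsection{Long times}

Repeating $\gamma_n$ already gives
\[
N_d(T,\varepsilon)\le CdTn^2\log^2n\qquad\text{for }T\ge1\text{ and }n=\lceil\log(T/\varepsilon)\rceil+3.
\]
We save almost a factor $n$ by using $\gamma_m$, with $m$ of order $\log n$, as a scheme in its own right. Here it matters that Theorem~\ref{thm_unit} applies to complex dilations of a unitary map.

\begin{theorem}\label{thm_upper}
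Let $d\ge1$, $T\ge1$ and $0<\varepsilon\le e^{-3}$, and put $n=\lceil\log(T/\varepsilon)\rceil$. Then
\[
N_d(T,\varepsilon)\le Cd\,(T+n)\,n\log^6n.
\]
\end{theorem}

\begin{proof}
Let $k=\lceil T/n\rceil$ and $t=T/k$, so that $k\le T$ and $1\le t\le n$. Let $m=\max\{3,\lceil\log n\rceil\}$. For a unitary $M$ with $|M|\le1$, put
\[
A=Mv,\qquad\Psi(h)=(hM)(S(\gamma_m)).
\]
We claim that this is a $(t,2m)$-scheme. Property~\ref{S1} holds because $A$ is anti-Hermitian. Property~\ref{S2} follows from~\eqref{eq_type} and the symmetry of $\gamma_m$.

To check~\ref{S3}, apply Theorem~\ref{thm_unit} to $hM$. This gives $\norm{\Psi(h)-e^{hA}}\le e^{-m}\le1/t$ for all complex $|h|\le1$. The difference vanishes to second order at $h=0$, since $\gamma_m$ has increment $v$. The Schwarz lemma now gives~\ref{S3}.

By Theorem~\ref{thm_comp}, there is a concatenation of at most $Cn^2\log^3n$ dilates of $\gamma_m$, independent of $M$, whose development is within $e^{-n}$ of $e^{tA}$. It has at most
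\[
Cn^2\log^3n\cdot dm^2\log^2m\le Cdn^2\log^6n
\]
segments. We repeat this path $k$ times. By unitarity the error is at most $ke^{-n}\le\varepsilon$, and $k\le(T+n)/n$.
\end{proof}

\subsection{Lattice Hamiltonians}

For a Hamiltonian with local interactions, the norm grows with the volume, whereas the number of exponentials should hardly do so. Let $\Gamma$ be a finite subset of $\Z^D$ with a finite dimensional Hilbert space at each site. Let $H=\sum_eH_e$, where $e$ runs over the nearest-neighbor edges of $\Gamma$, and $H_e$ is a Hermitian operator on the two sites of $e$ with $\norm{H_e}\le1$. Sorting the edges by direction and parity, write $H=H_1+\dots+H_{2D}$, where each $H_j$ is a sum over disjoint edges.

\begin{cor}\label{cor_lattice}
For $T\ge1$ and $0<\varepsilon\le e^{-3}$, the operator $e^{-iTH}$ is approximated within $\varepsilon$, up to a global phase, by a product of at most
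\[
C_D\,T\log^{C_D}(|\Gamma|T/\varepsilon)
\]
exponentials $e^{iaH_j}$. Here $C_D$ depends only on $D$, and the coefficients $a$ do not depend on the $H_e$.
\end{cor}

For product formulas, the corresponding bound of Childs and Su~\cite{CS} has an overhead $(|\Gamma|T/\varepsilon)^{o(1)}$. A polylogarithmic overhead was obtained by Haah, Hastings, Kothari and Low~\cite{HHKL}, who simulate blocks of the lattice by other algorithms.

\begin{proof}
Let $n\ge3$, take $\gamma_n$ in dimension $d=2D$, and let $R$ be the larger of $n$ and the number of segments of $\gamma_n$. Put $t_0=(12D(2R+1)^D)^{-1}$, $k=\lceil T/t_0\rceil$ and $t=T/k$. Let $Me_j=-itH_j$, $W=M(S(\gamma_n))$ and $U=e^{-itH}$.

Let $O$ be a unitary operator on one site. Denote by a prime the objects obtained by keeping only the edges with both ends within graph distance $R$ of that site. Then $|M'|\le1$, so $\norm{W'-U'}\le e^{-n}$ by Theorem~\ref{thm_unit}. Each exponential enlarges the support of $O$ by at most one step, so $W^*OW=W'^*OW'$.

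Next, $\operatorname{ad}_H^lO=\operatorname{ad}_{H'}^lO$ for $l\le R$. For every $l$, both have norm at most $(4D)^ll!$, because a nested commutator with $i$ edge terms meets at most $2D(i+1)$ edges. Hence
\[
\norm{U^*OU-U'^*OU'}\le2\sum_{l>R}3^{-l}\le e^{-n}.
\]

It follows that $V=WU^*$ satisfies $\norm{V^*OV-O}\le3e^{-n}$ for every single-site unitary $O$. Averaging conjugations over the unitary group of one site is therefore a contraction which moves $V$ by at most $3e^{-n}$. The composition of these averages over all sites maps $V$ to a scalar. Thus $V$ is within $6|\Gamma|e^{-n}$ of a scalar of modulus one. To conclude, repeat $W$ a total of $k$ times and take $n$ to be a large multiple, depending on $D$, of $\log(|\Gamma|T/\varepsilon)$.
\end{proof}

\section{Lower bound}\label{sec_lower}

In this section we show that each unit of time costs almost $\log(1/\varepsilon)$ exponentials. No restriction is placed on the size or sign of the coefficients.

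\begin{theorem}\label{thm_lower}
There are absolute constants $c,\varepsilon_0>0$ such that, for $d\ge2$, $0<\varepsilon\le\varepsilon_0$, $1\le T\le\varepsilon^{-1/4}$ and $L=\log(1/\varepsilon)$,
\[
N_d(T,\varepsilon)\ge c\,\frac{dTL}{\log L}.
\]
This remains true if Definition~\ref{def_N} is restricted to developments on $\C^2$.
\end{theorem}

For bounded $T$, a bound of order $L/\log L$ is known for general query algorithms~\cite{BCCKS}. The point of Theorem~\ref{thm_lower} is the product of $T$ with this quantity.

Splitting the coordinates into $\lfloor d/2\rfloor$ disjoint pairs, and letting $M$ vanish outside one pair, gives $N_d\ge\lfloor d/2\rfloor N_2$. We may therefore take $d=2$. Fix an axis path $\gamma$ from the origin, with $N$ segments, which satisfies the inequality of Definition~\ref{def_N} for developments on $\C^2$. We may assume that $L$ is large and that $1\le N\le TL$.

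\subsection{The characteristic function of the corners}

Give the point $ae_1+be_2$ the coordinates $y=a-b$ and $s=b$, so that the segment from $0$ to $Tv$ becomes $\{0\}\times[0,T]$. Let $\mu$ be the sum, over the segments of $\gamma$ parallel to $e_1$, of the unit mass at the final point minus the unit mass at the initial point. This is an integer-valued measure with total variation at most $2N$.

\begin{lem}\label{lem_char}
For all real $\xi,\zeta$ with $|\xi|,|\zeta|\le1/4$,
\[
\Big|\int e^{i(\xi y+\zeta s)}\,d\mu-i\xi\int_0^Te^{i\zeta s}\,ds\Big|\le8Le^{-L/4}.
\]
\end{lem}

\begin{proof}
Put $\eta=\zeta-\xi$ and
\[
A=\begin{pmatrix}i\xi&0\\0&0\end{pmatrix},\qquad B=\begin{pmatrix}i\eta&0\\0&0\end{pmatrix},\qquad X=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
For $\kappa\in\R$ define $M_\kappa e_1=e^{\kappa X}Ae^{-\kappa X}$ and $M_\kappa e_2=B$. This map is unitary with $|M_\kappa|\le1$. So the function $f(\kappa)=M_\kappa(S(\gamma))-e^{TM_\kappa v}$ satisfies $\norm f\le\varepsilon$.

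The first two derivatives of $e^{\kappa X}e^{aA}e^{-\kappa X}$ have norms at most $2$ and $4$, whatever the value of $a$. Using Duhamel's formula for the term $e^{TM_\kappa v}$, we get $\norm{f''}\le4N^2+T^2+2T\le4(N+T)^2$. Taylor's formula with step $\sqrt\varepsilon/(N+T)$ now gives
\[
\norm{f'(0)}\le4\sqrt\varepsilon\,(N+T)\le8Le^{-L/4}.
\]

We compute the $(1,2)$ entry of $f'(0)$. A segment from $ae_1+be_2$ to $a'e_1+be_2$ contributes $e^{i(\xi a+\eta b)}-e^{i(\xi a'+\eta b)}$. The $(1,2)$ entry of the derivative of $e^{TM_\kappa v}$ at $\kappa=0$ is $-i\xi\int_0^Te^{i\zeta s}ds$. Since $\xi a+\eta b=\xi y+\zeta s$, the claim follows.
\end{proof}

Thus, on functions with low frequencies, $\mu$ acts like the normal derivative integrated along the segment. The next lemma selects a part of the segment near which $\mu$ has few atoms.

\begin{lem}\label{lem_window}
There exist an interval $I\subset[0,T]$ of length $\ell\in[1,CL]$, a set $Z$ of atoms of $\mu$ with $|\mu|(Z)\le12N\ell/T$, and a function $\phi:\R\to[0,1]$, such that
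\begin{enumerate}[label=\upshape(\roman*)]
\item $\phi(s)=\int e^{i\zeta s}\,d\nu(\zeta)$ for a measure $\nu$ on $[-1/8,1/8]$ of total variation at most $\ell$, and
\item $\phi\ge1/2$ on $I$, and $\phi(s)\le e^{-L}$ at every atom $(y,s)$ of $\mu$ outside $Z$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $R=\lceil L\rceil$, and let $\psi$ be the probability density proportional to $\big(\sin(s/16R)/(s/16R)\big)^{2R}$. Its Fourier transform is supported in $[-1/8,1/8]$. For $\ell_0=C_1L$, with $C_1$ a large absolute constant,
\[
\int_{|s|\ge\ell_0/2}\psi(s)\,ds\le C\ell_0(32R/\ell_0)^{2R}\le e^{-L}.
\]

If $T\le\ell_0$, take $I=[0,T]$, $\phi=1$, and all the atoms for $Z$.

Otherwise let $\ell=\ell_0$. Then $[0,T]$ contains at least $T/(2\ell)$ disjoint half-open intervals of length $\ell$. Their concentric triples cover each point at most three times. So one of these intervals $I$ satisfies $|\mu|(\{s\in3I\})\le12N\ell/T$. Take for $Z$ the atoms with $s\in3I$, and put $\phi=\mathbf 1_{2I}*\psi$, where $2I$ is the concentric double of $I$.
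\end{proof}

\subsection{Separation from the diagonal}

If $Z$ is small, some polynomial of low degree vanishes on it. Dividing this polynomial by a suitable power of the normal coordinate produces a test function which is small on $Z$ but has a large normal derivative along the segment.

\begin{proof}[Proof of Theorem~\ref{thm_lower}]
With $\ell$ as in Lemma~\ref{lem_window}, put
\[
K=\Big\lfloor\frac\ell{16\pi}\Big\rfloor,\qquad D=\Big\lceil\frac{200\pi N}T\Big\rceil,\qquad\theta=\frac1{4(D+1)},\qquad r=L^{-5}.
\]
Note that $K,D\le CL$. Define the functions $u=e^{2\pi is/\ell}$ and $z=e^{i\theta y}-1$.

Since $\mu$ is integer-valued, $Z$ has at most $12N\ell/T<(D+1)(K+1)$ points. Hence there are polynomials $p_0,\dots,p_D$ of degree at most $K$, not all zero, such that
\begin{equation}\label{eq_vanish}
\sum_{k=0}^Dz^kp_k(u)=0\qquad\text{on }Z.
\end{equation}
Let $\norm{p_k}$ be the Euclidean norm of the coefficients of $p_k$. The sum of the moduli of these coefficients is at most $\sqrt{K+1}\norm{p_k}$. Normalize so that $\max_k\norm{p_k}=1$, and choose $j$ which maximizes $r^j\norm{p_j}$. Then $\norm{p_j}\ge r^D$. Our test function is
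\[
f(y,s)=\phi(s)\,\overline{p_j(u)}\,q(y,s),\qquad\text{where }q=\sum_{k=j}^Dz^{k-j+1}p_k(u).
\]

The function $f$ is a superposition of the characters $e^{i(\xi y+\zeta s)}$ with $|\xi|,|\zeta|\le1/4$, against a measure of total variation at most $\ell\,2^{D+2}(K+1)\norm{p_j}$. Lemma~\ref{lem_char} therefore gives
\begin{equation}\label{eq_test}
\Big|\int f\,d\mu-\int_0^T\partial_yf(0,s)\,ds\Big|\le8Le^{-L/4}\,\ell\,2^{D+2}(K+1)\norm{p_j}.
\end{equation}
We have $\partial_yf(0,s)=i\theta\phi(s)|p_j(u)|^2$. Since $I$ is a full period of $u$, Parseval's identity gives
\begin{equation}\label{eq_mainTerm}
\Big|\int_0^T\partial_yf(0,s)\,ds\Big|\ge\frac12\theta\ell\norm{p_j}^2.
\end{equation}

We next bound $q$ on $Z$. The choice of $j$ means that $r^{k-j+1}\norm{p_k}\le r\norm{p_j}$ for all $k$. Where $|z|\le r$, we apply this to the definition of $q$. Where $|z|>r$, we apply it to the expression
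\[
q=-\sum_{k<j}z^{k-j+1}p_k(u),
\]
which holds by~\eqref{eq_vanish} and contains no positive powers of $z$. In both cases $|q|\le(D+1)\sqrt{K+1}\,r\norm{p_j}$. As $|\mu|(Z)\le12L\ell$ and $\theta\ge c/L$, we obtain for large $L$
\begin{equation}\label{eq_inside}
\int_Z|f|\,d|\mu|\le12L\ell(D+1)(K+1)L^{-5}\norm{p_j}^2\le\frac14\theta\ell\norm{p_j}^2.
\end{equation}
At the remaining atoms $\phi\le e^{-L}$. Since $N\le Le^{L/4}$, their total contribution to $\int|f|\,d|\mu|$ is at most
\begin{equation}\label{eq_outside}
2Le^{-3L/4}\,2^{D+2}(K+1)\norm{p_j}.
\end{equation}

Combining~\eqref{eq_test}--\eqref{eq_outside} and dividing by $\theta\ell\norm{p_j}$, we find
\[
L^{-5D}\le\norm{p_j}\le C\,2^DL^3e^{-L/4}.
\]
Hence $D\ge cL/\log L$ for large $L$. By the definition of $D$, this gives $N\ge cTL/\log L$.
\end{proof}

\begin{remark}
For $T\le\varepsilon^{-1/4}$ the quantities $\log(T/\varepsilon)$ and $L$ are comparable, so Theorems~\ref{thm_upper} and~\ref{thm_lower} give~\eqref{eq_main}. For fixed $T$ and $d\ge2$ they give
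\[
L^{1-o(1)}\le N_d(T,\varepsilon)\le L^{2+o(1)}.
\]
We have not determined the exponent in this regime.
\end{remark}

\end{document}
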